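\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\cc}{\mathcal}
\newcommand{\fr}{\mathfrak}
\newcommand{\zz}{\mathbf z}
\newcommand{\IP}{1_{\mathbb P}}

\begin{document}
\title{The number of common values of $\phi$ and $\sigma$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the number of integers up to $x$ that are values of both Euler's function $\phi$ and the sum-of-divisors function $\sigma$ is $V_\phi(x)/(\log\log x)^{1+o(1)}$, where $V_\phi(x)$ counts the values of $\phi$ up to $x$. Both the lower and the upper bound are new. The proof combines Ford's description of typical totients with an estimate for primes in very short progressions, which we obtain from a determinant method recently introduced by OpenAI.
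\end{abstract}
\maketitle

\section{Introduction}

Erd\H os conjectured in the 1950s that Euler's function $\phi$ and the sum-of-divisors function $\sigma$ share infinitely many values. Let $V_\phi(x)$, $V_\sigma(x)$ and $V_{\phi,\sigma}(x)$ count the integers up to $x$ that are values of $\phi$, of $\sigma$, and of both, and write $\log_j$ for the $j$-fold logarithm. Ford, Luca and Pomerance \cite{FLP} proved the conjecture in the form $V_{\phi,\sigma}(x)\ge\exp((\log_2x)^\alpha)$ for some $\alpha>0$, and asked for the true order of $V_{\phi,\sigma}(x)$. Garaev \cite{Ga} showed that every fixed $\alpha$ is admissible.

Much more is known about the two ranges separately. Put
\[
a_i=(i+1)\log(i+1)-i\log i-1,\qquad F(z)=\sum_{i\ge1}a_iz^i,
\]
and let $\rho=0.5425\ldots$ satisfy $F(\rho)=1$. Sharpening work of Maier and Pomerance \cite{MP}, Ford \cite{F} proved that
\begin{equation}\label{ford}
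V_\phi(x)\asymp V_\sigma(x)\asymp\frac{x}{\log x}\exp\big(C(\log_3x-\log_4x)^2+D\log_3x-(D+\tfrac12-2C)\log_4x\big),
\end{equation}
where $C=1/(2|\log\rho|)$ and $D=2C(1+\log F'(\rho)-\log 2C)-3/2$. Ford and Pollack \cite{FP1} obtained $V_{\phi,\sigma}(x)=x/(\log x)^{1+o(1)}$ under a uniform prime $k$-tuples conjecture. In \cite{FP2} they proved $V_{\phi,\sigma}(x)\le V_\phi(x)/(\log_2x)^{1/2+o(1)}$, and asked how fast $V_{\phi,\sigma}/V_\phi$ really decays. We determine the exponent, with no hypothesis.

\begin{thm}\label{thm1}
For large $x$,
\[
V_{\phi,\sigma}(x)=\frac{V_\phi(x)}{\log_2x}\exp\big(O((\log_4x)^2)\big)=\frac{V_\phi(x)}{(\log\log x)^{1+o(1)}}.
\]
The lower bound holds even if we count only values $\phi(a)=\sigma(b)$ with $a,b$ squarefree.
\end{thm}

Thus the common values outnumber the primes by a factor $\exp((C+o(1))(\log_3x)^2)$. The last assertion answers another question from \cite{FLP}. We do not obtain the order of $V_{\phi,\sigma}(x)$ up to a constant factor; see Section~\ref{further}.

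The lower bound needs a substitute for twin primes. Let $\vartheta(n)=\log n$ for prime $n$, and $\vartheta(n)=0$ otherwise. Let $\Lambda_z(n)=\prod_{p\le z}(1-1/p)^{-1}$ if $n$ has no prime factor up to $z$, and $\Lambda_z(n)=0$ otherwise.

\begin{thm}\label{thm2}
For each $A>0$ there are integers $K$ and $B\ge A$ with the following property. Let $L=\log x$ and $L^B\le z\le L^{2B}$, and suppose that
\[
Y_1\ge L^B,\qquad Y_{i+1}\ge Y_i^{10},\qquad Y_K\le\exp(L^{1/100}).
\]
Let $U=Y_1\cdots Y_K$, and let $\cc M$ be the set of products $p_1\cdots p_K$ of primes $p_i\in(Y_i,2Y_i]$. Then for $\eps=\pm1$ and any weights $|w(a)|\le1$,
\[
\sum_{h\le x/U}\Big|\sum_{a\in\cc M}w(a)(\vartheta-\Lambda_z)(ah+\eps)\Big|\ll_A xL^{-A}.
\]
\end{thm}

The method behind Theorem~\ref{thm2} is that of OpenAI \cite[Theorem 3.1]{O}, which builds on \cite{HeR,Pi}. The determinant graph, the pads, the good vertices and the memory in Section~\ref{progressions} all come from \cite{O}. That estimate was extended to general shifts in \cite{HLWW}, and a form for almost all cofactors $h$ appears in \cite{TP}. We need arbitrary weights $w$, and $Y_i$ as small as a power of $\log x$, which \cite{O} does not provide. So we give a complete proof and quote no result from these papers. Our constants are ineffective, since we use Siegel's theorem.

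Theorem~\ref{thm2} is proved in Section~\ref{progressions}. Sections~\ref{shifted} and \ref{products} concern shifted primes and their products. The two halves of Theorem~\ref{thm1} are proved in Sections~\ref{lower} and \ref{upper}.

Here is the idea. Write $n=sd$, where $s$ is made of the primes up to $\exp((\log x)^{0.6})$. If $m=\prod(p_i-1)$ divides $s$ and $n/m+1$ is prime, then $n$ is a value of $\phi$, and there is a similar criterion for $\sigma$. We show that $s$ usually has nearly the same number of divisors $m$ of the two kinds. Tuning this number to about $\log x$ costs the factor $\log_2x$. There remains a problem of twin prime type in the variable $d$. Theorem~\ref{thm2} solves it at the price of an extra factor $a$ in one shifted prime. Since $w$ is arbitrary, we can require that $a$ be absorbed by a small shifted prime on the other side of the equation.

\section{Primes in short progressions}\label{progressions}

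Throughout, $x$ is large, $L=\log x$, $\eps=\pm1$, and $p,r$ denote primes. We write $\IP$ for the indicator of the primes, $P(n)$ for the largest prime factor of $n$, $e(t)=e^{2\pi it}$, and $n\sim N$ for $N<n\le2N$. For the upper bound sieve and the fundamental lemma see \cite{HR}, and for the other classical tools see \cite{IK}.

In this section implied constants may depend on $A$, but the exponent in $L^{O(1)}$ is absolute. We may assume that $w$ is real. Let $R=L^{A_0}$, with $A_0$ large in terms of $A$. Put $J=\lfloor L^{1/10}\rfloor$, and choose $K$ so that
\[
\Delta:=(J+1)^K\ge LR^4 .
\]
Finally take $B$ large in terms of $A_0$ and $K$.

Let $V=x^{1/5}$ and $z_1=\exp(L^{9/10})$. Let $\varrho$ be the indicator of the integers with no prime factor up to $z_1$, and put $\Pi=\prod_{p\le z_1}(1-1/p)$. For a character $\chi$ of modulus at most $R$, the Dirichlet series of $\mu\varrho\chi$ is $L(s,\chi)^{-1}\prod_{p\le z_1}(1-\chi(p)p^{-s})^{-1}$. By the Vinogradov--Korobov region and Siegel's theorem, it is holomorphic and $\ll L^{O(1)}$ for $\Re s\ge1-L^{-9/10}$, $|\Im s|\le2x^2$. Perron's formula gives
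\begin{gather}
\sum_{m\le M}\mu\varrho\chi(m)m^{-it}\ll Me^{-L^{1/11}}\qquad(V/2\le M\le x,\ |t|\le x^2),\label{mu1}\\
\sum_{d\le V}\frac{\mu\varrho(d)}d\ll e^{-L^{1/11}},\qquad\sum_{d\le V}\frac{\mu\varrho(d)\log d}d=-\frac1\Pi+O(e^{-L^{1/11}}).\label{mu2}
\end{gather}

\begin{lem}\label{typeII}
Let $M,N\ge V/2$ and $X=MN\ll x$. Let $\alpha$ be $\mu\varrho$ restricted to $m\sim M$, $m>V$. Let $\beta_n\ll L$ be real and supported on $n\sim N$ with $\varrho(n)=1$. Then
\[
\cc Q:=\sum_{h\ge1}\Big(\sum_{a\in\cc M}w(a)(\alpha*\beta)(ah+\eps)\Big)^2\ll XUL^{O(1)}/R .
\]
\end{lem}

\begin{proof}[Deduction of Theorem \ref{thm2}]
Suppose that $\gamma_d\ll L$ is supported on $d\le V^2$ with $\varrho(d)=1$. Put $\nu_\gamma(n)=\varrho(n)\sum_{d\mid n}\gamma_d$ and $m_\gamma=\Pi\sum\gamma_d/d$. We claim that
\begin{equation}\label{typeI}
\sum_{h\le x/U}\Big(\sum_{a}w(a)(\nu_\gamma-m_\gamma\Lambda_z)(ah+\eps)\Big)^2\ll xUL^{O(1)}/R .
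\end{equation}
Expand the square with variables $a,b\in\cc M$. The terms $a=b$ give $xL^{O(1)}$. If $a\ne b$, $d\mid ah+\eps$ and $d'\mid bh+\eps$, then $(d,d')$ divides $a-b$ and so equals $1$. By the fundamental lemma, each of the four resulting sums over $h$ is, up to sign,
\[
\frac xU\Big(m_\gamma^2\prod_{p\le z}\frac{1-\omega_p/p}{(1-1/p)^2}+O(L^{O(1)}/z)\Big),
\]
where $\omega_p$ counts the roots of $(ah+\eps)(bh+\eps)$ modulo $p$. Here we used that the factors with $z<p\le z_1$ multiply to $1+O(L/z)$, and that dropping the condition $(d,d')=1$ costs $L^{O(1)}/z_1$. The main terms cancel, which proves \eqref{typeI}.

Now multiply Vaughan's identity by $\varrho$. Apart from $n\le V$ and proper prime powers, which contribute $x^{1/2+o(1)}$, we get
\[
\vartheta=\nu_\gamma\log+\nu_{\gamma'}+(\mu\varrho1_{>V})*\big(\varrho\cdot(\Lambda1_{>V}*1)\big),
\]
where $\gamma=\mu\varrho1_{\le V}$ and $\gamma'=-\gamma\log-\gamma*(\Lambda\varrho1_{\le V})$. By \eqref{mu2}, $m_\gamma$ and $m_{\gamma'}-1$ are $O(1/R)$. Write $\log(ah+\eps)=\log a+\log h+O(1/ah)$, and apply \eqref{typeI} to the first two terms. Split the third into $O(L^2)$ dyadic pieces and apply Lemma~\ref{typeII}. Cauchy's inequality gives the bound $xL^{O(1)}R^{-1/2}$.
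\end{proof}

The rest of this section proves Lemma~\ref{typeII}. For a function $\Psi$ on $\mathbb Z$, let
\[
\cc Q(\Psi)=\sum w(a)w(b)\alpha_m\beta_n\alpha_{m'}\beta_{n'}\Psi\big(bmn-am'n'-\eps(b-a)\big),
\]
and let $\cc Q^*(\Psi)$ be the part with $(a,b)=(m,n')=(m',n)=1$. With $H=\lfloor U/R^2\rfloor$, put
\[
\kappa(t)=\frac1H\Big(1-\frac{|t|}H\Big)_+\sum_{q\le R}\ \sum_{\substack{c\bmod q\\(c,q)=1}}e(ct/q),\qquad\Psi=1_{t=0}-\kappa .
\]
Then $\kappa\ll R^4/U$ and $\sum|\Psi(t)|\ll R^2$. The transform $\widehat\kappa(\theta)$ is the sum of $(\sin\pi H\eta/H\sin\pi\eta)^2$ over the numbers $\eta=\theta-c/q$. Hence $\widehat\Psi\ll1$ everywhere, and
\begin{equation}\label{arcs}
\widehat\Psi(\theta)\ll R^{-2}\quad\text{if }|\theta-c/q|\le R/U\text{ for some }q\le R .
\end{equation}

If $(a,b)=1$, the equations $mn-\eps=ah$, $m'n'-\eps=bh$ are soluble in $h$ exactly when the argument of $\Psi$ vanishes. It follows that
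\begin{equation}\label{split}
\cc Q=\cc Q^*(\Psi)+\cc Q(\kappa)+O(XU/R).
\end{equation}
Indeed, each $a$ shares a factor with $O(U/Y_1)$ numbers $b$, and $a,b,mn$ leave $O(1)$ possibilities for $m'n'$. By divisor bounds, such pairs contribute $\ll XUR^4L^{O(1)}/Y_1$ to $\cc Q$ and $\cc Q(\kappa)$. Next suppose that $(a,b)=1$ and that $(m,n')$ or $(m',n)$ exceeds $1$. This common divisor exceeds $z_1$ and divides $bmn-am'n'=O(U)$, so $bmn=am'n'$. Such terms do not occur in $\cc Q$, and they contribute $\ll XR^4L^{O(1)}$ to $\cc Q(\kappa)$.

The next proof follows an idea of Matom\"aki and Radziwi\l\l\ \cite{MR}.

\begin{lem}\label{major}
We have $\cc Q(\kappa)\ll XU/R$.
\end{lem}

\begin{proof}
We have $\cc Q(\kappa)=\int_0^1\widehat\kappa|G|^2$, where $G(\theta)=\sum w(b)\alpha_m\beta_ne(\theta b(mn-\eps))$, and $\int_0^1|G|^2\ll XUL^{O(1)}$. Outside the arcs $\theta=c/q+\eta$ with $q\le R$, $|\eta|\le R^4/U$, we have $\widehat\kappa\ll R^{-2}$. On such an arc, split the range of $b$ into $O(R^4)$ intervals of length $U/R^4$, and expand $e(-\eps b\eta)$ in a Taylor series on each. Absorb $e(-\eps bc/q)$ into $w$, and expand $e(cbmn/q)$ in characters modulo $q$. These steps lose a bounded power of $R$. It therefore suffices to show, for any given $A_1$, any complex $|w|\le1$, and $B$ large, that
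\begin{equation}\label{maj}
\int_{|\eta|\le R^4/U}\Big|\sum w(b)\alpha_m\beta_n\chi(mn)e(\eta bmn)\Big|^2d\eta\ll XUL^{-A_1}.
\end{equation}

Put $Y=UX$ and $T=R^4X$. For any $c(y)$ supported on $y\asymp Y$,
\[
\int_{|\eta|\le T/Y}\Big|\sum c(y)e(\eta y)\Big|^2d\eta\ll\frac1Y\int_{\mathbb R}\frac{|\sum c(y)y^{-it}|^2}{1+t^2/T^2}\,dt .
\]
To see this, take $g$ with $\|g\|_2=1$ supported on $|\eta|\le T/Y$, and multiply $\widehat g$ by a smooth cutoff to $y\asymp Y$. By Plancherel's theorem, the Mellin transform $\tilde g$ of the product satisfies $\int(1+t^2/T^2)|\tilde g(it)|^2dt\ll1/Y$. Mellin inversion, Cauchy's inequality and duality give the assertion.

In \eqref{maj} the Dirichlet polynomial is a product $G_wG_\alpha G_\beta$. By the mean value theorem, $\int|G_\alpha G_\beta|^2(1+t^2/T^2)^{-1}dt\ll R^4X^2L^{O(1)}$. So the $t$ with $|G_w(t)|\le UL^{-A_2}$ are acceptable, for $A_2$ large in terms of $A_0,A_1$. The same theorem disposes of $|t|>x^2$.

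Let $\cc T$ be any $1$-separated set of the remaining $t$. Put $j=\lceil2L/\log U\rceil$. The coefficients of $G_w^j$ are at most $j!^K$, so the discrete mean value theorem gives
\[
|\cc T|\ll L^2(2^Kj^KL^{2A_2})^j\ll x^{O((K+A_2)/B)}.
\]
Van der Corput's method gives $\sum_{n\sim N}n^{it}\ll N/(1+|t|)+N^{1-c}$ for $|t|\le2x^2$, with an absolute $c>0$. For large $B$, the Hal\'asz--Montgomery inequality therefore yields $\sum_{\cc T}|G_\beta(t)|^2\ll N^2L^{O(1)}$. Bounding $G_\alpha$ by \eqref{mu1} and $G_w$ trivially, we obtain \eqref{maj}.
\end{proof}

The estimate for $\cc Q^*(\Psi)$ will use only the size and support of $\alpha,\beta$, so we may assume that $M\le N$. Let $\cc P_i$ be the set of primes $p\sim Y_i$. Let $\cc S$ be the set of squarefree $S$ composed of $J+1$ primes from each $\cc P_i$. A \emph{pad} of $S$ is a divisor $D$ with $S/D\in\cc M$; there are $\Delta$ of them. Put $Z=\exp(L^{1/8})$ and $T=\lceil2L^{1/8}\rceil$, so that every $S\in\cc S$ is at most $Z^{1/2}$.

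Let $\xi$ be a nonzero real linear form on $\mathbb R^2$. A \emph{vertex} is a pair $\fr v=(\zz,S)$ with $\zz\in\mathbb Z^2$ primitive, $S\in\cc S$ and $S<\xi(\zz)\le2S$. Define a real symmetric matrix by
\[
\cc K\big((\zz,Db),(\zz',Da)\big)=w(a)w(b)\,\Psi\big(\det(\zz,\zz')/D-\eps(b-a)\big)
\]
when $a,b\in\cc M$ are coprime and $D\mid\det(\zz,\zz')$, all other entries being zero. Given $\zz,D,a,b$ and the determinant, there are $O(1)$ choices for $\zz'$.

Choose $\zz^*$ with $\det(\zz,\zz^*)=1$, and put $\psi=\xi(\zz^*)/\xi(\zz)$, which is well defined modulo $1$. The vertex $(\zz,S)$ is \emph{good} if, for each $i$,
\begin{equation}\label{good}
\|(nD-n'D')\psi\|>Y_i^{-3/4}
\end{equation}
for all pads $D,D'$ of $S$ and integers $0\le n,n'\le Y_i^{1/4}$ with $nD\ne n'D'$. For given $S$, the other $\psi\in[0,1)$ have measure $\ll\Delta^2Y_1^{-1/4}$.

We declare some vertices to be \emph{live}, in one of two ways. In the \emph{arithmetic case}, $\xi(\zz)=z_1/M$, and $(\zz,S)$ is live if $S\mid z_1$. In the \emph{random case}, $\xi$ is arbitrary, we choose independently and uniformly a line through $0$ in each $\mathbb F_p^2$, and $(\zz,S)$ is live if $\zz$ lies on the chosen line for every $p\mid S$. In both cases $\cc A$ is the matrix obtained from $\cc K$ by keeping only entries between good live vertices.

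\begin{lem}\label{random}
In the random case, $\mathbb E\,\cc A^{2T}(\fr v,\fr v)\le\Theta^{2T}/S$ for every vertex $\fr v=(\zz,S)$, where $\Theta\asymp\Delta L/R$ is independent of $\xi$ and $\fr v$.
\end{lem}

\begin{proof}
Put $e_p(\zz,\circ)=(p+1)^{-1/2}$, and $e_p(\zz,l)=1_{\zz\in l}-1/(p+1)$ for each line $l$ in $\mathbb F_p^2$. Summing over $y=\circ$ and over all lines $y$, we have
\begin{equation}\label{gram}
\sum_ye_p(\zz,y)e_p(\zz',y)=1_{p\mid\det(\zz,\zz')}.
\end{equation}
A \emph{state} is a good vertex $(\zz,S)$ together with a memory $\fr m$. The memory assigns $\circ$ or a line to each $p\in\bigcup\cc P_i$ not dividing $S$. At most $L$ primes may receive a line, and we call these \emph{remembered}. Define a symmetric matrix $\cc B$ on states by multiplying the above entry of $\cc K$ by
\[
\prod_{p\mid b}e_p(\zz,\fr m'(p))\prod_{p\mid a}e_p(\zz',\fr m(p))
\]
if $\fr m$ and $\fr m'$ agree on the primes not dividing $Dab$, and by $0$ otherwise. If $\fr v^\circ$ denotes a good vertex $\fr v$ with nothing remembered, then
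\[
\mathbb E\,\cc A^{2T}(\fr v,\fr v)=\cc B^{2T}(\fr v^\circ,\fr v^\circ)\prod_{p\mid S}(p+1)^{-1}.
\]
To check this, fix a closed walk of vertices and sum over the memories one prime at a time. (At most $2TK\le L$ primes can be remembered.) While $p$ stays in $S$, the line of $\zz$ modulo $p$ does not change. If $p$ leaves at $\zz$ and next returns at $\zz'$, we get the factor \eqref{gram}. If $p$ occurs but is absent at the start, its first entry and last exit together give $1/(p+1)$. The product of these factors and $\prod_{p\mid S}(p+1)^{-1}$ is the probability that the walk is live.

It remains to prove that $\|\cc B\|\ll\Delta L/R$. Let $\cc B_0$ consist of the entries for which no prime factor of $ab$ is remembered at either end.

\emph{The matrix $\cc B_0$.} It preserves the memory. For a fixed memory it is a principal submatrix of $\sum_D\cc K_D$, where $\cc K_D$ consists of the entries of $\cc K$ between good vertices with common pad $D$, multiplied by $\prod_{p\mid ab}(p+1)^{-1/2}$. Each vertex has $\Delta$ pads, so it suffices to show that $\|\cc K_D\|\ll L/R$. We may drop the condition $(a,b)=1$, since the added entries have row sums $\ll R^2/Y_1$.

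The relation $D\mid\det(\zz,\zz')$ is an equivalence relation on primitive vectors, and we treat each class separately. All relevant vectors have $\xi\asymp DU$, and adjacent ones have determinant $O(DU)$. So we can cut the class into sectors, each interacting only with itself and its two neighbours, such that two neighbouring sectors lie in
\[
E=\{\mathbf y:\ |\xi(\mathbf y)|\le C_0\xi(\zz),\ |\det(\zz,\mathbf y)|\le C_0DU\}
\]
for any good vertex $(\zz,Db)$ in them, with $C_0\ll1$. The class lies in the lattice $\Gamma=\mathbb Z\zz+\mathbb ZD\zz^*$. A nonzero point $j\zz+tD\zz^*$ of $(R/U)E$ would have $0<|t|\ll R$ and $\|tD\psi\|\ll R/U$, contrary to \eqref{good}. By Minkowski's second theorem, $\Gamma$ has a basis in which $\Gamma\cap E$ lies in a box $|y_i|\le H_i$ with
\[
H_1H_2\asymp U,\qquad H_1,H_2\ll U/R .
\]

On this box, the matrix $e(\theta\det(\mathbf y,\mathbf y')/D)$ is a tensor product of two matrices of the form $e(\pm\theta mn)$. Its norm is $\ll U$, and is also
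\[
\ll\sum_{|n|\le2H_2}\min(H_1,\|\theta n\|^{-1})\ll(U/q+H_1+H_2+q)\log U
\]
when $(c,q)=1$ and $|\theta-c/q|\le q^{-2}$. Choose $q\le U/R$ with $|\theta-c/q|\le R/(qU)$. If $q\le R$ we use \eqref{arcs}. In every case, $|\widehat\Psi(\theta)|$ times this norm is $\ll UL/R$.

Now write $\Psi$ as a Fourier integral. A test function $f(\zz,b)$ enters through
\[
f_\theta(\zz)=\sum_bf(\zz,b)w(b)e(\pm\theta b)\prod_{p\mid b}(p+1)^{-1/2},
\]
and $\int_0^1\|f_\theta\|^2d\theta\le\|f\|^2/U$. Cauchy's inequality gives $\|\cc K_D\|\ll L/R$.

\emph{The other entries.} Let $\cc C$ consist of the absolute values of the entries of $\cc B$ for which $\fr m$ remembers a prime factor of $a$. Then $|\cc B-\cc B_0|\le\cc C+\cc C^{\mathsf T}$ entrywise. We use Schur's test, giving a state the weight $\prod(p+1)^{-1/2}$, taken over the primes that divide $S$ or are remembered. After summing over $\fr m'$, the weighted row sum of $|\cc B|$ at $(\zz,S,\fr m)$ is at most
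\begin{equation}\label{row}
3^K\sum_{D,a,\zz'}\big|\Psi\big(\det(\zz,\zz')/D-\eps(b-a)\big)\big|\prod_{p\mid a}\Big(\frac1p+I_p\Big).
\end{equation}
Here $I_p=1$ if $\fr m(p)$ is a line containing $\zz'$, and $I_p=0$ otherwise. The $a$ with no remembered prime contribute $O(\Delta R^2)$. We show that the others contribute $O(L)$. This gives $\|\cc C\|\ll(L\Delta R^2)^{1/2}\le\Delta/R$, as required.

Expand the product in \eqref{row}. The terms without a factor $I_p$ contribute $\ll\Delta R^2L/Y_1$. In any other term, let $p\in\cc P_i$ be the largest prime for which $I_p$ is chosen. Write $a=cpn$, with $c$ composed of the smaller primes and $n$ of the larger ones; note that $c\le Y_i^{1/8}$. There are at most $L$ choices for $p$. The factors belonging to $c$ have product at most $1$, and total $O(L^{K-1})$ over $c$. Those belonging to $n$ have product $1/n$.

For the part $\kappa$ of $\Psi$, the vector $\zz'$ is primitive and lies both in $E$ and in a lattice of index $Dp$. If two such vectors are independent, the number of lattice points in $E$ is $\ll\operatorname{area}(E)/Dp$. So there are $O(1+U/p)$ choices for $\zz'$, and the contribution is $\ll\Delta L^KR^4/Y_1$.

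For the part $1_{t=0}$, we have $\zz'=j\zz+\eps(S-Da)\zz^*$ with $j+\eps(S-Da)\psi=O(1)$. Since $p\mid a$ and $p\nmid S$, the condition $I_p=1$ fixes $j$ modulo $p$. Dividing by $p$, we find that $Dcn\psi$ lies within $O(1/Y_i)$ of a point of $\mathbb R/\mathbb Z$ that does not depend on $D,c,n$. If $i=K$, then $n=1$, and \eqref{good} leaves at most one pair $D,c$ for each $p$. This contributes $O(L)$. If $i<K$, then for given $D,c,p$, \eqref{good} shows that the possible $n$ are more than $Y_i^{1/8}$ apart. They all have the same order of magnitude, so $\sum1/n\ll Y_i^{-1/8}$. This contributes $\ll\Delta L^KY_1^{-1/8}$. Since $B$ is large, the total is $O(L)$.
\end{proof}

We now compare the two cases. Let $\Phi(\fr v)$ be one of two quantities. The first is $\cc A^{2T}(\fr v,\fr v)$. The second is $\sum_{\fr v'\text{ live}}|\cc K(\fr v,\fr v')|$ if $\fr v$ is live and not good, and $0$ otherwise.

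\begin{lem}\label{transfer}
Let $\Phi_{u,u'}$ denote the random case with $\xi(\mathbf y)=(uy_1+u'y_2)/M$. Then in the arithmetic case, for each $S\in\cc S$,
\[
\sum_{z_2\sim N}\Phi(\zz,S)=\frac{6N}{\pi^2}\int_{SM}^{2SM}\!\!\int_0^u\mathbb E\,\Phi_{u,u'}\big((1,0),S\big)\frac{du'\,du}u+O(XM^{-1/4}).
\]
\end{lem}

\begin{proof}
For $\zz=(u,v)$, choose $\zz^*=(u',v')$ with $0\le u'<u$, so that $u'v\equiv-1\pmod u$. In the basis $\zz,\zz^*$, the form $\xi$ becomes the one in the statement, and $(\mathbf y,S')$ is live when $S'\mid uy_1+u'y_2$. The quantity $\Phi$ is a sum over walks of length at most $2T$. The identity $y_2'\xi(\mathbf y)-y_2\xi(\mathbf y')=\xi(1,0)\det(\mathbf y,\mathbf y')$ shows that all coordinates on such a walk are at most $Z^{O(T)}$. Hence there are $Z^{O(T)}$ candidate walks. We can also cut the range of $(u,u')$ by lines into $Z^{O(T)}$ convex cells, such that whether a candidate pair is a vertex, and whether it is good, depend only on the cell.

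Fix a cell and a walk. Either the walk cannot be live, in both cases, or it is live when $(u,u')$ lies on a prescribed line modulo each prime factor of some squarefree $q\le Z^{O(T)}$. In the random case the probability is then $\prod_{p\mid q}(p+1)^{-1}$. For fixed $u$, Weil's bound for incomplete Kloosterman sums and the Erd\H os--Tur\'an inequality let us replace the number of $v\sim N$ by $N/u$, with error $O(q^2u^{2/3})$ in the sum over $u'$. Counting coprime pairs $(u,u')$ by M\"obius inversion then gives the integral over the cell, with error $O(q^2NL)$. The total error is $Z^{O(T)}(M^{5/3}+N)$, and $Z^{O(T)}=x^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{typeII}]
In the arithmetic case, put $f(\zz,S)=\alpha_{z_1/S}\beta_{z_2}$ on live vertices and $f=0$ elsewhere, so that $\|f\|^2\ll|\cc S|XL^2$. Writing $\zz=(Dbm,n')$ and $\zz'=(Dam',n)$, we get
\[
\langle f,\cc Kf\rangle=\cc Q^*(\Psi)\prod_i\binom{|\cc P_i|-2}J,
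\]
and the product is $\gg|\cc S|\Delta/U$. For the second choice of $\Phi$, the expectation in Lemma~\ref{transfer} is $\ll\Delta R^2/S$. It vanishes unless $u'/u$ lies in a set of measure $\ll\Delta^2Y_1^{-1/4}$. So replacing $\cc K$ by $\cc A$ costs $O(|\cc S|X)$.

Partition the support of $f$ into blocks $I$, by placing $z_1/z_2$ in intervals of length $Z/N^2$. Each block has $O(Z^2)$ vertices and interacts only with itself and its two neighbours. The spectral theorem gives $\|\cc A1_I\|^{2T}\le\sum_{\fr v\in I}\cc A^{2T}(\fr v,\fr v)$. Hence $\sum_I\|\cc A1_I\|^{2T}\ll|\cc S|X\Theta^{2T}$, by Lemmas~\ref{random} and \ref{transfer}. Since $\|\cc A1_I\|\le2\Theta+(2\Theta)^{1-2T}\|\cc A1_I\|^{2T}$, we obtain
\[
\langle f,\cc Af\rangle\ll\Theta\|f\|^2+Z^2L^24^{-T}|\cc S|X\Theta\ll|\cc S|XL^2\Theta .
\]
Thus $\cc Q^*(\Psi)\ll XUL^3/R$. Now apply \eqref{split} and Lemma~\ref{major}.
\end{proof}

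\section{Shifted primes times a random integer}\label{shifted}

We now free the notation of Section~\ref{progressions}, except for that of its first paragraph. Put $\fr s(n)=0$ for odd $n$, and for even $n$ put
\[
\fr s(n)=2\prod_{p>2}\Big(1-\frac1{(p-1)^2}\Big)\prod_{p\mid n,\ p>2}\frac{p-1}{p-2}>1 .
\]
This function has mean value $1$. Let $E(n)=\IP(n+\eps)-\fr s(n)/\log n$. Let $K'$ be the number $K$ that Theorem~\ref{thm2} gives for $A=60$, and put $\eta_i=3^{i-K'}/400$. A \emph{box for $x$} is a set $\cc M$ as in that theorem, in which each $Y_i$ is a power of $2$ with $L^{\eta_i}\le\log Y_i\le L^{2\eta_i}$. There are at most $L$ boxes.

\begin{lem}\label{smoothweights}
For each box $\cc M$ and each interval $\cc I\subset[x^{1/10},x]$,
\[
\sum_h\Big|\sum_{a\in\cc M,\ ah\in\cc I}\frac{E(ah)}{ah}\Big|\ll L^{-20}.
\]
\end{lem}

\begin{proof}
Cut the range of $h$ into $O(L^{31})$ intervals $(H,(1+L^{-30})H]$. On each, replace $h$ by $H$ in the weight $1_{\cc I}(ah)/(ah\log ah)$, at a total cost $O(L^{-25})$. Theorem~\ref{thm2} then lets us replace $\IP(n+\eps)$ by $\Lambda_z(n+\eps)/\log n$, with $z=L^{3B/2}$.

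Now fix $h$ and all prime factors of $a$ but the largest, and sum over that prime. If $r\le z$ and $r\nmid h$, the condition $r\mid ah+\eps$ has density $1/(r-1)$. Since $\log Y_{K'}\ge L^{1/400}$, the fundamental lemma and the Bombieri--Vinogradov theorem apply with error $O(L^{-30})$. They let us replace $\Lambda_z(ah+\eps)$ by
\[
\prod_{r\le z}\frac r{r-1}\prod_{r\le z,\ r\nmid h}\frac{r-2}{r-1}=\fr s(ah)\big(1+O(L/z)\big).\qedhere
\]
\end{proof}

The next lemma is a form of the iterated sieve of \cite{MP} and \cite[Section 5]{F}. Let $\mathbf c$ run over the $h\times h$ matrices of positive integers. Write $n(\mathbf c)$ for the product of all entries, and $N_i$ for the product along a line (row or column) $i$.

\begin{lem}\label{sieve}
Let $\cc L$ be a nonempty set of lines, each with a sign $\eps_i$ and a number $t_i\ge2$. Suppose that $\beta(\mathbf c)\ge0$ does not decrease when an entry is divided by a prime factor that is at least $\min t_i$. Let $\sum^*$ run over the $\mathbf c$ with $n(\mathbf c)\le x^2$ such that, for all $i\in\cc L$, the number $N_i+\eps_i$ is prime and $P(N_i)\ge t_i$, and such that $(N_i,\eps_i)\ne(N_j,\eps_j)$ for each row $i$ and column $j$ in $\cc L$. Then
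\[
\sum\nolimits^*\frac{\beta(\mathbf c)}{n(\mathbf c)}\le\frac{(h\log_2x)^{O(h)}}{\prod_{i\in\cc L}\log t_i}\sum_{\mathbf c}\frac{\beta(\mathbf c)}{n(\mathbf c)}.
\]
If $\sum^*$ is restricted to $n(\mathbf c)\sim X$, the bound may be divided by $\log\max t_i$.
\end{lem}

\begin{proof}
Order the prime factors of all the entries by size, with multiplicity, breaking ties arbitrarily. Each line of $\cc L$ has a top prime. Let $r_1\ge r_2\ge\cdots$ be these top primes. There are $h^{O(h)}$ ways to specify their cells and the lines they top. Remove them to get a matrix $\mathbf c'$, for which $\beta(\mathbf c)\le\beta(\mathbf c')$.

Fix $\mathbf c'$, and sum over $r_1$, then $r_2$, and so on. At its turn, $r_j$ occurs only in those remaining primality conditions that belong to the one or two lines it tops. These require distinct linear forms in $r_j$ to be prime. By the upper bound sieve, uniformly in the other variables,
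\[
\sum\frac1{r_j}\ll(\log_2x)^{O(1)}\prod(\log t_i)^{-1},
\]
the product being over those lines. If $n(\mathbf c)\sim X$, then $r_1\ge\max t_i$ lies in a dyadic interval, which saves one more logarithm.
\end{proof}

Put $y_\lam=\exp\exp\lam$. For an integer $\lam$, say that $n$ has \emph{level} $\lam$ if $y_{\lam-1}<n\le y_\lam$. On the integers of level $\lam$, define measures
\[
\pi^\eps_\lam(n)=\frac{\IP(n+\eps)}n,\qquad\pi_\lam(n)=\frac{\fr s(n)}{n\log n}.
\]
Both have mass $1+O(e^{-\lam})$. Let $\mathsf t_y$ be the probability measure proportional to $1/t$ on the integers with $P(t)\le y$. We write $*$ for Dirichlet convolution and $\|\cdot\|$ for the $\ell^1$ norm.

\begin{lem}\label{TV}
There is an absolute $c>0$ such that $\|\mathsf t_y*(\pi_\lam^\eps-\pi_\lam)\|\ll e^{-c\lam}$ for $y\ge y_\lam$.
\end{lem}

\begin{proof}
Since $\mathsf t_y$ is the convolution of $\mathsf t_{y_\lam}$ with a probability measure, we may take $y=x=y_\lam$, so that $L=e^\lam$. The $n$ with $P(n)\le x^{1/\lam^2}$ carry mass $O(1/L)$. Let $E_*$ be $E$ restricted to the other $n$ of level $\lam$, and put $G=1*E_*$. We must show that $\sum|G(s)|/s\ll L^{1-c}$, summed over $P(s)\le x$. Let $\zeta=\frac12+\delta$, with $\delta>0$ small and fixed. By Cauchy's inequality,
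\[
\Big(\sum\frac{|G(s)|}s\Big)^2\le\sum\frac{\zeta^{-\Omega(s)}}s\sum\frac{\zeta^{\Omega(s)}G(s)^2}s\ll L^{1/\zeta+\zeta}\,\Sigma,
\]
where
\[
\Sigma=\sum_{n,n'}\frac{\zeta^{\Omega([n,n'])}}{[n,n']}E_*(n)E_*(n').
\]

Write $n=du$ and $n'=du'$, with $d=(n,n')$. For each $i$, consider the least power $Y_i$ of $2$ such that $L^{\eta_i}\le\log Y_i\le L^{2\eta_i}$ and $u$ has a prime factor $p\sim Y_i$. Call $(d,u,u')$ \emph{marked} if every $Y_i$ exists and $duu'$ has exactly one prime factor $p\sim Y_i$, counted with multiplicity.

For marked triples with a given box $\cc M$, write $n=ah$ with $a\in\cc M$. The conditions on $h,n'$ do not involve $a$, apart from the level of $ah$, and $[n,n']=a[h,n']$. Since $\sum_{n'\le x}(h,n')/n'\ll L\tau(h)$, the contribution to $\Sigma$ is
\[
\ll L\sum_h\tau(h)\Big|\sum_{a\in\cc M,\ ah\text{ of level }\lam}\frac{E(ah)}{ah}\Big|\ll L^{-7},
\]
by Cauchy's inequality and Lemma~\ref{smoothweights}. All boxes together give $O(L^{-6})$.

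Give all triples with $P(duu')\le x$ the weight $\zeta^{\Omega(duu')}/duu'$, which has total $\asymp L^{3\zeta}$. The proportion for which some $Y_i$ does not exist is $\ll L^{-\zeta\eta_1}$. The proportion with two prime factors in one of the relevant dyadic intervals is $\ll L^{-\eta_1}$. Now use $|E(n)|\le\IP(n+\eps)+O(\lam/L)$, and apply Lemma~\ref{sieve} to the first row and column of $\left(\begin{smallmatrix}d&u\\u'&1\end{smallmatrix}\right)$. The unmarked triples with $n\ne n'$ contribute $\ll\lam^{O(1)}L^{3\zeta-2-\eta_1/2}$. In the same way, the terms $n=n'$ contribute $\ll\lam^{O(1)}L^{\zeta-1}$. Finally,
\[
1/\zeta+4\zeta-2=2+O(\delta^2),\qquad1/\zeta+2\zeta-1=2-2\delta+O(\delta^2),
\]
so the lemma follows when $\delta$ is small enough.
\end{proof}

\section{Products of normal shifted primes}\label{products}

From now on $\ell=\log_2x$, and $k$ is the largest integer with $\rho^k\ell\ge(\log\ell)^{30}$. Thus $k\asymp\log\ell$ and $\rho^k\ell\asymp k^{30}$. We write $G\lesssim H$ for $G\le H\exp(O(\log^2k))$.

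Following \cite{F}, define $g_i$ by $\sum_{i\ge0}g_iz^i=1/(1-F(z))$. The only singularity in $|z|\le\rho$ is a simple pole at $\rho$. So, for some $c_0<1$,
\begin{equation}\label{g}
0<g_i=\rho^{-i-1}F'(\rho)^{-1}\big(1+O(c_0^i)\big).
\end{equation}
For a vector $\bl$ with last entry $\lam_j$, put $\delta_i=\lam_i-\sum_{h=1}^{j-i}a_h\lam_{i+h}$. Then
\begin{equation}\label{invert}
\lam_i=\sum_{h\ge i}g_{h-i}\delta_h,\qquad\sum_{i\ge1}a_i\lam_i=\sum_{i\ge1}g_i\delta_i .
\end{equation}
Let $W_j=\ell^j/(j!\,g_1\cdots g_j)$ and $W=W_k$. Since $W_j/W_{j-1}\asymp k^{30}\rho^{j-k}/j$, we have $W_j\lesssim W$ for all $j$. By Stirling's formula, \eqref{g} and \eqref{ford}, each of $V_\phi(x)$ and $xW/L$ is $\lesssim$ the other. So Theorem~\ref{thm1} amounts to
\begin{equation}\label{goal}
\frac{xW}{\ell L}\lesssim V_{\phi,\sigma}(x)\lesssim\frac{xW}{\ell L}.
\end{equation}

Let $\Omega(n;\mu,\lam)$ count the prime factors of $n$ in $(y_\mu,y_\lam]$ with multiplicity. Call a prime factor \emph{small} if it is at most $y_{k^4}$. A prime $p$ is \emph{normal} if each of $n=p\pm1$ has at most $2k^4$ small prime factors and satisfies
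\[
|\Omega(n;\mu,\lam)-(\lam-\mu)|<k^2\sqrt\lam\qquad(k^4\le\mu<\lam\le\log_2n).
\]
For $X\le2x$, the proportion of primes up to $X$ that are not normal is $\ll\ell^6e^{-k^4/6}$. The same bound holds for the proportion of values of $\phi$ or $\sigma$ up to $x$ that have a preimage divisible by such a prime. See \cite[Lemmas 2.6 and 2.8]{F} and \cite[Section 2.1]{FP2}. A normal prime $p\le2x$ has $\Omega(p\pm1)\le4\ell$.

Suppose that $k^4\le\mu\le k^{20}$ and $j\le2k$, and let $\ell+1\ge\lam_0\ge\dots\ge\lam_j\ge\mu$ be integers. A \emph{product of type} $(\bl,\eps)$ is an expression
\[
n=w(p_0-\eps)\cdots(p_j-\eps)
\]
with $P(w)\le y_\mu$, each $p_i$ normal, and $p_i-\eps$ of level $\lam_i$. Put $|\bl|=\sum_{i\ge1}\lam_i$. Let $\cc N$ be the completely multiplicative function with
\[
\cc N(r)=1\quad(r\le y_\mu),\qquad\cc N(r)=1+\#\{i\ge1:r\le y_{\lam_i}\}\quad(r>y_\mu).
\]
By Mertens' theorem, for $\lam\ge\mu$,
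\begin{equation}\label{Nsum}
\sum_{P(n)\le y_\lam}\frac{\cc N(n)}n\ll e^{\lam+|\bl|},\qquad\sum_{n\le x}\cc N(n)\ll xe^{|\bl|}.
\end{equation}
Put $\lam_{j+1}=\mu$. A product of type $(\bl,\eps)$ has $\Omega(n;\lam_{i+1},\lam_i)=(i+1)(\lam_i-\lam_{i+1})+O(k^3\sqrt{\lam_0})$. Multiplying by $\log(i+1)$ and summing gives
\begin{equation}\label{Nsize}
\log\cc N(n)=|\bl|+\sum_{i=1}^ja_i\lam_i+O\big(k^5\sqrt{\lam_0}+k^2\mu\big).
\end{equation}

\begin{lem}\label{pairs}
Consider pairs of products, of types $(\bl,\eps)$ and $(\bl',\eps')$, with the same value $n\le x$. If $\eps=\eps'$, suppose that they have no prime $p_i$ in common. With $\cc N$ attached to $\bl$, the sum over such pairs satisfies
\[
\sum\frac1{n\cc N(n)}\le\exp\big(-\lam_0-|\bl|+O(k^2\mu)\big).
\]
If $n\sim X$, the bound may be multiplied by $e^{-\lam_0}$.
\end{lem}

\begin{proof}
Two factorizations of $n$ are the row and column products of some matrix, which we pad with ones to make it square. Apply Lemma~\ref{sieve} to the lines that belong to shifted primes, with $\log t_i=e^{\lam_i-1}/4\ell$, and similarly for the columns. Take $\beta=1/\cc N(n)$ if every prime factor of every line is within the bound ($y_{\lam_i}$, $y_{\lam'_i}$ or $y_\mu$) for that line, and $\beta=0$ otherwise. A prime $r>y_\mu$ is then allowed in at most $\cc N(r)\cdot\#\{i\ge0:r\le y_{\lam'_i}\}$ cells. Hence
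\[
\sum_{\mathbf c}\frac{\beta(\mathbf c)}{n(\mathbf c)}\le\exp\big(\lam_0'+|\bl'|+O(k^2\mu)\big).
\]
The sieve saves $\exp(-\lam_0-|\bl|-\lam_0'-|\bl'|+O(k^2))$, and the result follows.
\end{proof}

\section{The lower bound in Theorem \ref{thm1}}\label{lower}

Let $\cc F$ be the set of integer vectors $\bl=(\lam_1,\dots,\lam_k)$ satisfying
\begin{gather*}
0.54\ell\le\lam_1\le0.55\ell,\qquad\lam_2\le0.3\ell,\qquad\lam_{i+1}\le0.6\lam_i,\qquad k^{28}\le\lam_k\le k^{30},\\
\delta_i\ge\lam_i/k^4\quad(1\le i\le k),\qquad\Big|\sum a_i\lam_i-\ell\Big|\le\sqrt\ell .
\end{gather*}

\begin{lem}\label{family}
We have $|\cc F|\gtrsim W/\sqrt\ell$.
\end{lem}

\begin{proof}
Put $\theta_0=(\log k)^2/k$, and consider the real vectors
\[
\lam_i=\ell\Big(\theta_0\rho^i+\sum_{h=i}^k\frac{g_{h-i}}{g_h}\theta_h\Big),\qquad k^{-3}\le\theta_h\le\frac{5\log k}k,
\]
for which $|\sum a_i\lam_i-\ell|\le\frac12\sqrt\ell$. By \eqref{invert}, this last condition confines $\theta_1+\dots+\theta_k$ to an interval of length $\ell^{-1/2}$ around a point of $[1-\theta_0,1]$. A uniformly random point of such a slice of the positive orthant obeys the bounds on $\theta_h$ with probability $1-o(1)$. So these vectors have volume
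\[
\gg\frac{\ell^k}{g_1\cdots g_k}\cdot\frac{(1-2\theta_0)^k}{(k-1)!\sqrt\ell}\gtrsim\frac W{\sqrt\ell}.
\]
They satisfy $\delta_i\ge\ell\theta_i/g_i\gg\rho^i\ell/k^3$. Also, by \eqref{g},
\[
\lam_i=\rho^i\ell\Big(\theta_0+\sum_{h\ge i}\theta_h+O\Big(\frac{\log k}k\Big)\Big).
\]
Hence $\lam_1/\ell$ and all the ratios $\lam_{i+1}/\lam_i$ are $\rho+o(1)$, and $\lam_k\asymp k^{30}\theta_0$. Rounding the coordinates changes each $\delta_i$ and $\sum a_i\lam_i$ by $O(k^2)$, and so gives a member of $\cc F$.
\end{proof}

Next we prepare the small shifted primes that will absorb the factor $a$ of Theorem~\ref{thm2}. Take $K,B$ from that theorem with $A=10$, and put $x^*=L^{3\cdot100^KB}$. Let $\cc G$ be the set of products $f=ab$ of the following kind. The factor $a$ lies in a set $\cc M$ of the theorem in which each $Y_i$ is a power of $2$ with $1\le\log Y_i/(100^iB\ell)\le2$. The factor $b$ lies in a box for $x^*$. Then $1\ll\sum_{\cc G}1/f\ll k^{O(1)}$.

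Apply Lemma~\ref{smoothweights} at $x^*$ with $h=av$, where $v\le L$; note that $h$ determines $a$ and $v$. We get
\[
\sum_{v\le L}\frac1v\Big|\sum_{f\in\cc G}\frac{E(fv)}f\Big|\ll\ell^{-19}.
\]
So there is a set $\cc V$ of even integers $v\le L$, with $\sum_{\cc V}1/v\asymp\ell$, such that
\begin{equation}\label{aux1}
\sum_{f\in\cc G}\frac{\IP(fv+\eps)}f\gg\frac1\ell\qquad(v\in\cc V,\ \eps=\pm1).
\end{equation}
The upper bound sieve, applied to the largest prime factor of $f$, gives for distinct $v,v'\in\cc V$
\begin{equation}\label{aux2}
\sum_{f\in\cc G}\frac{\IP(fv+\eps)}f\ll\frac{k^{O(1)}}\ell,\qquad\sum_{f\in\cc G}\frac{\IP(fv+\eps)\IP(fv'+\eps)}f\ll\frac{k^{O(1)}}{\ell^2}.
\end{equation}

Let $y=y_{0.6\ell}$. An \emph{$\eps$-representation} of an integer $s$ with $P(s)\le y$ is a factorization
\[
s=uvm,\qquad v\in\cc V,\qquad m=(p_1-\eps)\cdots(p_k-\eps),
\]
in which the levels of the $p_i-\eps$ form a vector of $\cc F$. Given $s$, let $\fr g(n)$ be the sum of $1/r$ over the primes $r\mid n$ with $r\nmid s$ and $\exp(k^{40})<r\le L$.

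\begin{lem}\label{S}
There is a set $\cc S$ of integers $s\le\exp(L^{0.7})$ with $P(s)\le y$, each having at most $\ell^2$ distinct prime factors and at most $k^6$ small ones, such that
\[
\sum_{s\in\cc S}\frac1{s\log y}\gtrsim\frac W{\ell L},
\]
and such that the following holds for each $s\in\cc S$ and each $\eps$. There is a set $\cc U^\eps(s)$ of $\asymp\ell L$ integers $u$, each with an $\eps$-representation $s=u\,v(u)\,m$. No value $v(u)$ occurs more than $kL$ times, and
\begin{equation}\label{spread}
\sum_{u_1,u_2\in\cc U^\eps(s)}\fr g(u_1-u_2)\ll ke^{-k^2}(\ell L)^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\mathsf v$ be the probability measure proportional to $1/v$ on $\cc V$. Put
\[
\nu^\eps=\frac1{|\cc F|}\sum_{\bl\in\cc F}\mathsf t_y*\mathsf v*\pi^\eps_{\lam_1}*\dots*\pi^\eps_{\lam_k}.
\]
This has mass $1+o(1)$. It gives each $\eps$-representation of $s$ the weight $1/(sZ)$, where $Z\asymp|\cc F|\ell\log y$ does not depend on $s$ or $\eps$. Define $\nu$ in the same way with $\pi_\lam$ in place of $\pi_\lam^\eps$. Replacing one factor at a time by Lemma~\ref{TV}, we get
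\begin{equation}\label{close}
\|\nu^\eps-\nu\|\ll\exp(-ck^{28}).
\end{equation}

\emph{Step 1. Discarding representations.} We discard three sets of representations, each of weight $O(1/\ell)$.

First, discard those in which some $p_i$ is not normal, or $u>\exp(L^{0.65})$, or $\omega(u)>\ell$, or $uv$ has more than $k^5$ small prime factors, or $\Omega(u;k^4,\lam_k)<0.6\lam_k$. For $u$ and $v$ the required bounds are standard tail estimates, since the exponents of different primes are independent under $\mathsf t_y$, and $\mathsf v\ll\mathsf t_L$. Any $s$ with a remaining representation has the size and the numbers of prime factors stated in the lemma.

Second, discard those with $vm=v'm'$ for a different choice of $v'$ and normal primes $p_i'$. Cancel the common primes. We are left with two products as in Lemma~\ref{pairs}, with $\mu=k^4$. Let $\lam_0^*>\lam_1^*>\cdots$ be the levels in the first. If $\lam_0^*=\lam_j$, then $\lam_i^*\le\lam_{j+i}$, so
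\[
\lam_0^*-\sum_{i\ge1}a_i\lam_i^*\ge\delta_j\ge\lam_0^*/k^4 .
\]
By Lemma~\ref{pairs} and \eqref{Nsize}, the reciprocal sum of these products is at most
\[
\exp\big(-\lam_0^*/k^4+O(k^5\sqrt{\lam_0^*})\big)\le\exp(-k^{23}).
\]
Summing over the levels and the cancelled primes loses only $\ell^{O(k)}$. The remaining $\eps$-representations of a given $s$ have distinct $u$.

Third, group the remaining representations of $s$ into \emph{clusters} according to $v,p_1,\dots,p_{k-1}$ and $\lam_k$. Discard the clusters with fewer than $e^{k^2}$ members. Given these data, the pair $(u,p_k)$ has weight $\mathsf t_y(s')$, where $s'=u(p_k-\eps)$, and $\Omega(s';k^4,\lam_k)\ge1.5\lam_k$. Such $s'$ have $\mathsf t_y$-measure $O(e^{-c\lam_k})$. So the discarded weight is $\ll\exp(k^2-ck^{28})$.

Let $\cc U=\cc U^\eps(s)$ be the set of surviving $u$. By Cauchy's inequality, for any $r$,
\[
\#\{u_1,u_2\in\cc U:r\mid u_1-u_2\}\le|\cc U|\sum_{\text{clusters }\cc C}\frac{\#\{u_1,u_2\in\cc C:r\mid u_1-u_2\}}{|\cc C|}.
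\]
Within a cluster, and for $r\nmid s$, we have $r\mid u_1-u_2$ only if $r$ divides the difference of the two primes $p_k$. A nonzero difference has $O(\exp(k^{30}))$ prime factors. Multiplying by $1/r$ and summing, we get
\[
\sum_{u_1,u_2}\fr g(u_1-u_2)\ll|\cc U|\sum_{\cc C}\big(\log\ell+|\cc C|e^{-k^2}\big)\ll ke^{-k^2}|\cc U|^2 .
\]

\emph{Step 2. The typical number of representations.} We claim that, with $\nu$-probability at least $0.9$,
\begin{equation}\label{typical}
\log(sZ\nu(s))=\ell+O(\sqrt\ell).
\end{equation}
Choose $\bl\in\cc F$ uniformly, and then choose $s=uvn_1\cdots n_k$ according to the corresponding term $\nu_{\bl}$ of $\nu$. Attach $\cc N$ to $\lam_1,\dots,\lam_k$ with $\mu=k^4$, and put $\cc E=\log\cc N(s)-|\bl|$. Note that $\log(Z/\log y)\ll k^2$.

By \eqref{Nsum}, the measure $e^{\cc E}/(s\log y)$ has bounded mass for each $\bl$. So, outside a set of $\nu$-measure $o(1)$, we have $s\nu(s)\log y\ge e^{\cc E-k^3}$ for every $\bl\in\cc F$. In the other direction, with probability $1-o(1)$ we have $\nu(s)\le\ell\nu_{\bl}(s)$, and $s$ has at most $k^6$ small prime factors. In that case $s$ has at most $\cc N(s)(k+2)^{k^6}$ factorizations $uvn_1\cdots n_k$, and so $s\nu(s)\log y\le\exp(\cc E+O(k^7))$. Hence the left side of \eqref{typical} is $\cc E+O(k^7)$ with probability $1-o(1)$.

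The measure $\pi_\lam$ is $\ll$ the probability measure proportional to $\fr s(n)/n$ on $P(n)\le y_\lam$, under which the exponents of different primes are independent. So, with $\lam_{k+1}=k^4$, the count $\Omega(n_h;\lam_{i+1},\lam_i)$ differs from $\lam_i-\lam_{i+1}$ by $O(\sqrt{\lam_i})$ on average when $h\le i$. The same holds for $u$. Therefore
\[
\mathbb E\,\Big|\cc E-\sum a_i\lam_i\Big|\ll k^6+\sum_i(i+1)\log(i+1)\sqrt{\lam_i}\ll\sqrt\ell,
\]
and \eqref{typical} follows from the definition of $\cc F$.

\emph{Step 3. Tuning.} Write $s=s^\flat s^\sharp$, where $s^\sharp$ is composed of the primes in $(y_{0.3\ell},y_{0.4\ell}]$ and $s^\flat$ of the others. Only $u$ and $n=n_1$ contribute to $s^\sharp$. In $\pi_{\lam_1}(n)$, replace $\fr s(n)$, $\log n$ and the level of $n$ by those of $n^\flat$. This changes the measure by $O(e^{-c\ell})$ in norm. Indeed, the $n$ with $n^\sharp>y_{0.41\ell}$ have negligible mass. For the others, $\fr s$ and $\log$ change by a factor $1+O(e^{-0.1\ell})$, and those whose level changes have mass $\ll\ell e^{(0.1+0.41-0.54)\ell}$.

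We obtain a measure $\nu'$ with $\|\nu-\nu'\|\ll e^{-c\ell}$, under which $s^\flat$ and $s^\sharp$ are independent and $s^\sharp$ has law proportional to $\tau(s^\sharp)/s^\sharp$. Thus $R(s):=sZ\nu'(s)$ satisfies $R(s)=\tau(s^\sharp)R(s^\flat)$. Up to an error $O(e^{-c\ell})$, the number $s^\sharp$ is squarefree and $\omega(s^\sharp)$ is Poisson with mean $0.2\ell+o(1)$.

Define the integer $N(s^\flat)$ by $\ell L<2^NR(s^\flat)\le2\ell L$. Since $\nu'(s)\asymp\nu(s)$ outside a set of measure $o(1)$, \eqref{typical} shows that $N(s^\flat)=0.2\ell+O(\sqrt\ell)$ with probability at least $1/2$. Let $\cc S_0$ be the set of $s$ with $s^\sharp$ squarefree and $\omega(s^\sharp)=N(s^\flat)$. Then
\[
\nu'(\cc S_0)\asymp\ell^{-1/2},\qquad R(s)\asymp\ell L\quad(s\in\cc S_0).
\]

Remove from $\cc S_0$ those $s$ for which, for some $\eps$, the ratio $\nu^\eps(s)/\nu'(s)$ lies outside $[\frac12,2]$, or more than half of the $\eps$-representations were discarded. By \eqref{close} and Step~1, we lose $\nu'$-measure $O(1/\ell)$.

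Finally, let $\nu_0^\eps$ be $\nu^\eps$ without the factor $\mathsf v$. Lemma~\ref{TV} and the independence argument above apply to it as well, so $\nu_0^\eps(\cc S_0)\ll\ell^{-1/2}$. If some $v$ occurs in more than $kL$ representations of $s\in\cc S_0$, then $\nu_0^\eps(s)\gg k\ell L/(sZ)\gg k\nu'(s)$. Removing these $s$ too, we lose measure $O(\ell^{-1/2}/k)$.

The remaining set $\cc S$ has $\nu'(\cc S)\gg\ell^{-1/2}$, and $|\cc U^\eps(s)|\asymp\ell L$ on it. By Lemma~\ref{family},
\[
\sum_{s\in\cc S}\frac1{s\log y}\asymp\frac{Z\nu'(\cc S)}{\ell L\log y}\gg\frac{|\cc F|}{L\sqrt\ell}\gtrsim\frac W{\ell L}.\qedhere
\]
\end{proof}

We can now prove the lower bound in \eqref{goal}. For $f=ab\in\cc G$, put $\hat f=2^KUb$, where $U$ belongs to the set $\cc M$ containing $a$. Thus $f\le\hat f\ll f$. Consider quadruples $(f,f',s,d)$ with $f,f'\in\cc G$, $s\in\cc S$, and
\[
d\sim X_0:=x/(12s\hat f\hat f'),\qquad d\text{ free of primes up to }y .
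\]
Let $\Xi=\Xi(f,f',s,d)$ be the number of pairs $(u,u')\in\cc U^{+1}(s)\times\cc U^{-1}(s)$ for which
\begin{equation}\label{four}
6fud+1,\qquad f'v(u)+1,\qquad6f'u'd-1,\qquad fv(u')-1
\end{equation}
are all prime. If $\Xi>0$, then $n=6ff'sd\le x$ is a common value. Indeed, with $s=uv(u)m$,
\[
n=(6fud)\cdot f'v(u)\cdot m
\]
is a product of numbers $p-1$, and the primes are distinct because their sizes differ. In the same way $n$ is a product of numbers $p+1$ with distinct primes. So $n$ has squarefree preimages under both $\phi$ and $\sigma$.

The number $n$ determines $d$. It has $O(k^6)$ small prime factors, and $f,f'$ are products of boundedly many of them. Hence each $n$ arises from at most $k^{O(1)}$ quadruples. Put $Q=\sum_{s\in\cc S}x/(s\log y)$. By Lemma~\ref{S} and Cauchy's inequality, it suffices to prove that
\begin{equation}\label{moments}
\sum\Xi\gg Q,\qquad\sum\Xi^2\ll k^{O(1)}Q .
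\end{equation}

\emph{The first moment.} We bound $L^2\Xi$ from below by giving the first and third numbers in \eqref{four} the weight $\vartheta$. We claim that both weights can be replaced by $\Lambda_z$, with $z=L^{3B/2}$, at a total cost $O(xL^{-5})$.

For the first number, fix the set $\cc M$ containing $a$, and fix $b$, $f'$, $m$, $v=v(u)$ and $v'=v(u')$. Put $h=6bud$ and $w(a)=\IP(abv'-1)$. The number $h$ determines $u$, $d$ and $s$. The sum over $u'$ of the remaining weights does not involve $a$, and it is $O(kL^2)$. So Theorem~\ref{thm2}, applied with $x/(mvf')$ in place of $x$, bounds the error by $O(kL^{-8}x/(mvf'))$. There are $L^{1+o(1)}$ choices for $\cc M,b,v'$, and $\sum1/(mvf')\ll L$. This proves the claim for the first number, and the third is treated in the same way.

Thanks to the factor $6$, the fundamental lemma gives
\[
\sum_d\Lambda_z(6fud+1)\Lambda_z(6f'u'd-1)\gg X_0/\log y .
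\]
Summing over $f,f'$ by \eqref{aux1}, and then over $u,u',s$, we get a main term $\gg L^2Q$. Since $Q\ge x/L^2$, the first bound in \eqref{moments} follows.

\emph{The second moment.} Fix $f,f',s$ and two pairs $(u_1,u_1')$, $(u_2,u_2')$. They give $e\in\{2,3,4\}$ distinct linear forms in $d$. By the upper bound sieve, the number of $d$ is
\[
\ll\frac x{ff'sL^e\log y}\prod_r\Big(1+\frac1r\Big)^{O(1)}.
\]
Here $r$ runs over the prime factors of $ff's$ and of the nonzero numbers among
\[
u_1-u_2,\qquad u_1'-u_2',\qquad fu_i+f'u_j'\quad(i,j\in\{1,2\}).
\]
The primes up to $\exp(k^{40})$ contribute $k^{O(1)}$ to the product. The larger primes that divide $ff's$ or exceed $L$ contribute $O(1)$. The product is therefore $\ll k^{O(1)}+\ell^{O(1)}\fr G$, where $\fr G$ is the sum of $\fr g$ over the listed nonzero numbers, with the primes dividing $ff'$ omitted.

For the term $\fr G$, we ignore the second and fourth conditions in \eqref{four}. There are $O((\ell L)^e)$ choices of the two pairs. The differences are handled by \eqref{spread}. If $r\le L$ and $r\nmid ff's$, then the condition $r\mid fu_i+f'u_j'$ puts the largest prime factor of $f$ in one residue class modulo $r$. By the Brun--Titchmarsh inequality, this saves a factor $r$ in the sum over $f$. So the term $\fr G$ contributes $\ll\ell^{O(1)}e^{-k^2}Q\ll Q$.

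Put $N^\eps(f)=\#\{u\in\cc U^\eps(s):fv(u)+\eps\text{ is prime}\}$. The other term contributes
\[
\ll k^{O(1)}\sum_{s\in\cc S}\frac x{s\log y}\prod_{\eps=\pm1}\ \sum_{f\in\cc G}\frac1f\Big(\frac{N^\eps(f)}L+\frac{N^\eps(f)^2}{L^2}\Big).
\]
Each $v$ occurs at most $kL$ times, so \eqref{aux2} shows that the inner sum is $\ll k^{O(1)}$. This proves \eqref{moments}, and with it the lower bound. \qed

\section{The upper bound in Theorem \ref{thm1}}\label{upper}

We follow the outline of \cite{FP2}. The gain comes from treating the threshold between too few and too many representations with an error $k^{O(1)}$, in place of $\ell^{1/2+o(1)}$. We use the following theorem of Elliott \cite{E}: uniformly for real additive functions $\fr f$, real $h$ and $X\ge2$,
\begin{equation}\label{elliott}
\#\{p\le X:h<\fr f(p-1)\le h+1\}\ll\frac X{\log X}\Big(4+\min_{t\in\mathbb R}\Big(t^2+\sum_{r\le X}\frac{\min(1,|\fr f(r)-t\log r|)^2}r\Big)\Big)^{-1/2}.
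\end{equation}

Call a set of values \emph{negligible} if it has $O(x/\ell L)$ elements. Let $n=\phi(a)=\sigma(b)\le x$, so that $a,b\ll x\ell$. Outside a negligible set we may assume that $n\ge x/L^2$, that $\Omega(n)\le10\ell$, that the squarefull parts of $a$ and $b$ are at most $L^6$, and that all prime factors of $ab$ are normal.

Let $p_0>\dots>p_j$ be the prime factors of $a$ for which $p_i-1$ has level $\lam_i\ge k^{20}$. Then
\[
n=w(p_0-1)\cdots(p_j-1),
\]
where $w$ is a totient with $P(w)\le y_{k^{20}}$ and $\log_2w\le2k^{20}$. There is a similar factorization coming from $b$. Since $P(n)\ge x^{1/20\ell}$, we have $\lam_0=\ell+O(k)$.

\begin{lem}\label{structure}
Outside a negligible set, we have $j<2k$, and
\[
\delta_i\ge-\lam_i/k^3,\qquad g_i\lam_i\ll\ell\qquad(0\le i\le j).
\]
The same holds for the factorization coming from $b$.
\end{lem}

\begin{proof}
The two cases are alike, and we treat $a$. Put $j_1=\min(j,2k)$, and form the $\delta_i$ from $(\lam_0,\dots,\lam_{j_1})$. There are $\ell^{O(k)}$ such vectors. Fix one with $\delta_i<-\lam_i/k^3$ for some $i$, and attach $\cc N$ to $(\lam_i,\dots,\lam_{j_1})$ with $\mu=k^4$.

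Suppose that $i\ge1$, and write $n=(p_0-1)\cdots(p_{i-1}-1)m$. Then $P(m)\le y_{\lam_i}$, and \eqref{Nsize} gives a lower bound for $\cc N(m)$. By \eqref{Nsum},
\[
\sum\frac1m\le\exp\big(\delta_i+O(k^5\sqrt{\lam_i})\big)\le\exp(-k^{16}).
\]
Summing over $p_0\ge x^{1/20\ell}$, and then over $p_1,\dots,p_{i-1}$, gives at most $\ell^{O(k)}e^{-k^{16}}x/L$ values of $n$. If $i=0$, the second bound in \eqref{Nsum} gives the same result.

So we may assume that $\delta_i':=\delta_i+\lam_i/k^3\ge0$ for all $i\le j_1$. By \eqref{g} and \eqref{invert},
\[
g_i\lam_i\le\sum_{h\ge i}g_ig_{h-i}\delta_h'\ll\sum_{h\ge0}g_h\delta_h'=\lam_0+k^{-3}\sum_{h\le j_1}g_h\lam_h .
\]
Hence $\max g_i\lam_i\ll\ell$. Since $g_{2k}>\ell^{3/2}$, this forces $j_1=j<2k$.
\end{proof}

As $a_1+a_2>1.29$, the bound for $\delta_0$ shows that $\lam_2\le0.8\ell$ when $j\ge2$. It follows that $m:=n/(p_0-1)\le x^{2/3}$.

Now attach $\cc N$ to $\bl$ with $\mu=k^{20}$, and put
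\[
\cc E=\log\cc N(n)-|\bl|-\ell .
\]
For each $\bl$, \eqref{Nsum} shows that $O(e^{-k^{23}}x/L)$ integers $n\le x$ have $\cc E>k^{23}$. For each pair of types, Lemma~\ref{pairs} shows that the number of common values $n\sim X$ with $\cc E<-k^{23}$ is
\[
\ll X\exp\big(\ell-2\lam_0-k^{23}+O(k^{22})\big)\ll e^{-k^{23}/2}X/L .
\]
Both sets remain negligible after summing over the $\ell^{O(k)}$ types. So we may assume that $|\cc E|\le k^{23}$. By \eqref{Nsize},
\begin{equation}\label{slab}
\sum_{i\ge1}a_i\lam_i=\ell+O(k^5\sqrt\ell),
\end{equation}
and in particular $\lam_1\ge\ell/k^2$.

Fix $\bl$ and $m$. Then $\log\cc N(p_0-1)$ lies in a fixed interval of length $2k^{23}$. Apply \eqref{elliott} with $\fr f=\log\cc N$ and $X=x/m+1$. For $y_\mu<r\le y_{\lam_1}$ we have $\log2\le\fr f(r)\le\log2k$. So, for any $t$, the primes in this range with $|\fr f(r)-t\log r|<\frac12$ have reciprocal sum $O(\log k)$. The minimum in \eqref{elliott} is therefore $\gg\ell/k^2$, and the number of $p_0$ is
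\[
\ll\frac{k^{24}}{\sqrt\ell}\cdot\frac x{mL}.
\]
By \eqref{ford} and partial summation, the sum of $1/w$ over the totients with $\log_2w\le2k^{20}$ is $\lesssim1$. Hence $\sum1/m\lesssim1$ for each $\bl$.

It remains to count the vectors $\bl$. There are $O(k)$ choices for $\lam_0$ and for $j$. Given $\lam_2,\dots,\lam_j$, \eqref{slab} leaves $O(k^5\sqrt\ell)$ choices for $\lam_1$. The map $(\lam_2,\dots,\lam_j)\mapsto(\delta_2,\dots,\delta_j)$ is triangular with unit diagonal, so the unit cubes based at the images of integer vectors are disjoint. By Lemma~\ref{structure}, \eqref{invert} and the bound $g_j\ll\ell/k^{20}$, these cubes lie in a simplex
\[
g_it_i\ge-O(\ell/k^3),\qquad\sum_{i=2}^jg_it_i\le\ell+O(\ell/k^2).
\]
Its volume is $\ll\ell^{j-1}/((j-1)!\,g_2\cdots g_j)\ll kW_j/\ell$. Altogether, the number of remaining common values is
\[
\lesssim\frac x{L\sqrt\ell}\cdot\sqrt\ell\cdot\frac W\ell=\frac{xW}{\ell L}.
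\]
This proves \eqref{goal} and Theorem~\ref{thm1}. \qed

\section{Further problems}\label{further}

\begin{enumerate}
\item Theorem~\ref{thm1} leaves a factor $\exp(O((\log_4x)^2))$ undetermined. In both halves of the proof, the common values come from a layer at the boundary of Ford's simplex. A layer of bounded thickness has relative volume about $\log_3x/\log_2x$. This suggests the following statement, which we have not proved.
\begin{conj}
$V_{\phi,\sigma}(x)\asymp V_\phi(x)\log_3x/\log_2x$.
\end{conj}

\item It is conjectured in \cite{FLP} that for all $i\ge2$ and $j\ge1$, some integer has exactly $i$ preimages under $\phi$ and exactly $j$ under $\sigma$. Do such integers make up a positive proportion of the common values?
\end{enumerate}

\end{document}
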